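\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.3in,8.8in},centering,letterpaper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\CP{\mathbb{CP}^2}
\def\bCP{\overline{\mathbb{CP}^2}}
\def\del{\partial}
\def\tb{\operatorname{tb}}
\def\rot{\operatorname{rot}}
\def\Wh{\operatorname{Wh}}
\def\Mod{\operatorname{Mod}}
\def\SWF{\operatorname{SWF}}
\def\s{\mathfrak{s}}

\begin{document}

\title{From zero surgeries to exotic simply connected four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Manolescu and Piccirillo proposed to detect an exotic copy of a closed, simply connected $4$-manifold $W$ by finding two knots with the same $0$-surgery, exactly one of which bounds a nullhomologous disk in the punctured $W$. We construct such knots. In our examples $W$ is symplectic and both knots are topologically slice. Exchanging the two knot traces yields a manifold homeomorphic to $W$, and the second knot shows that it is not diffeomorphic to $W$. The disk for the first knot comes from a general theorem on nullhomologous embeddings of Stein traces. The second knot is obstructed using the Bauer--Furuta invariant of a $4$-manifold with boundary.
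\end{abstract}

\maketitle

\section{Introduction}
Let $W$ be a closed, simply connected $4$-manifold, and let $W^\circ$ be the complement of an open ball. A knot in $S^3=\del W^\circ$ is called \emph{H-slice in $W$} if it bounds a smooth nullhomologous disk in $W^\circ$. Building on the approach of Freedman, Gompf, Morrison and Walker \cite{FGMW} to the smooth Poincar\'e conjecture, Manolescu and Piccirillo \cite{MP} suggested looking for knots $K$ and $K'$ with
\begin{equation}\label{eq:goal}
S^3_0(K)\cong S^3_0(K'),\qquad K\text{ H-slice in }W,\qquad K'\text{ not H-slice in }W.
\end{equation}
Such a pair both builds and detects an exotic manifold. The disk for $K$ gives an embedded knot trace in $W$. If we replace it by the trace coming from $K'$, we get a manifold $W'$ that is homeomorphic to $W$, and in which $K'$ is H-slice. Hence $W'$ is not diffeomorphic to $W$.

To our knowledge, no example of \eqref{eq:goal} has been known for any closed, simply connected $W$. The candidates for $W=\#^n\CP$ listed in \cite{MP} were eliminated by Nakamura \cite{Nak1}, and later searches, such as that of Dunfield and Gong \cite{DG}, have produced only further candidates. For indefinite $W$, each half of the strategy has been made to work separately. Manolescu, Marengon and Piccirillo \cite{MMP} showed that a trefoil is H-slice in $\#^3\CP\,\#^{20}\bCP$ but not in $K3\#\bCP$; their two manifolds are not constructed from a $0$-surgery homeomorphism. Nakamura \cite{Nak2} obtained exotic elliptic surfaces by exchanging knot traces, but distinguished them by other means. He called a solution of \eqref{eq:goal} a \emph{strongly exotic H-slice trace surgery}, and left its existence open. We prove that solutions exist.

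\begin{theorem}\label{thm:main}
There are a closed, simply connected, symplectic $4$-manifold $W$ and topologically slice knots $K$ and $K'$ such that $S^3_0(K)\cong S^3_0(K')$, the knot $K$ is H-slice in $W$, and $K'$ is not H-slice in $W$. Exchanging the traces produces an exotic copy of $W$ in which $K'$ is H-slice.
\end{theorem}

The obstruction for $K'$ applies in many other manifolds and homology classes.

\begin{definition}\label{def:eta}
A closed $4$-manifold has \emph{property $\eta$} if $b_1=0$, $b_2^+\equiv3\pmod 4$, and some spin$^c$ structure of formal dimension zero has odd Seiberg--Witten invariant.
\end{definition}

By Taubes' theorem \cite{Taubes}, symplectic manifolds with $b_1=0$ and $b_2^+\equiv 3\pmod 4$ have property $\eta$.

\begin{theorem}\label{thm:strong}
For every $c\geq0$, the examples in Theorem~\ref{thm:main} can be chosen so that $W$ has property $\eta$, and so that $K'$ bounds no smooth disk of self-intersection at least $-c$ in $Z^\circ$, for any $Z$ with property $\eta$.
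\end{theorem}

The main difficulty is that the two knots must behave in opposite ways. We want the trace of the mirror of $K$ to be Stein, while the mirror of $K'$ should act like the left-handed trefoil. Yasui \cite{Yasui} found knots with the same $0$-surgery where one is more positive than the other, but here we need the sign to change. We use a special RBG link, in the sense of \cite{MP}, whose $R$ component is the $1$-framed right-handed trefoil. Both sides of the argument depend on this framing. It equals the maximal Thurston--Bennequin number of $R$, which allows us to tangle $B$ with $G$ so that one knot becomes arbitrarily positive, at the cost of only two double points for the other. It also exceeds $2g(R)-2$, which allows a second tangle to make the other knot arbitrarily negative.

We then need a nullhomologous disk for $K$. Stein traces are known to embed in closed symplectic manifolds, but the usual constructions do not kill their second homology. The following result fills this gap.

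\begin{theorem}\label{thm:null}
Suppose that a knot $J$ has a Legendrian representative with $\tb\geq|\rot|+1$. Then the mirror of $J$ is H-slice in a closed, simply connected, symplectic $4$-manifold with $b_2^+\equiv3\pmod4$.
\end{theorem}

To obstruct $K'$ we follow an idea from \cite{MMP} (see also \cite{IMT}): cap off a hypothetical disk to get an essential sphere in a connected sum whose Bauer--Furuta invariant is nonzero. In \cite{MMP} the cap comes from a Legendrian representative of the knot, and we have no such representative for $K'$. Instead we allow one extra summand, a knot trace of framing $-14$ whose relative invariant is a homotopy equivalence. Manifolds with boundary play a similar role in the Heegaard Floer adjunction inequality of Hedden and Raoux \cite{HR}.

\begin{remark}
Our manifolds $W$ are indefinite, and we make no attempt to keep them or the knots small. We do not settle whether \eqref{eq:goal} can occur for $S^4$ or $\#^n\CP$, the cases of primary interest in \cite{MP}. Exotic structures on those manifolds would follow from a recent announcement by OpenAI \cite{OAI}; see \cite{AP, Ver}. That work uses skein lasagna modules rather than sliceness, and nothing here depends on it.
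\end{remark}

\subsection{Organization of the paper}
In Section~\ref{sec:knots} we construct the knots. In Section~\ref{sec:null} we prove Theorem~\ref{thm:null} using Lefschetz fibrations. Section~\ref{sec:BF} contains the obstruction. In Section~\ref{sec:proof} we deduce Theorems~\ref{thm:main} and~\ref{thm:strong}.

\subsection{Conventions}
Manifolds are smooth, compact, connected and oriented, and embeddings of codimension zero preserve orientation. Surfaces are smooth unless they are called locally flat. We write $\overline K$ for the mirror of $K$, $U$ for the unknot, $\nu$ for a tubular neighborhood, and $X_n(K)$ for $B^4$ with an $n$-framed $2$-handle attached along $K$.

If $Z$ is a $4$-manifold, possibly with boundary, then $Z^\circ$ is the complement of an open ball in its interior. The new boundary component, with the boundary orientation, is identified with $S^3$. The \emph{square} of a surface in $Z^\circ$ with boundary in $S^3$ is its normal Euler number relative to the Seifert framing of each boundary component. We use three standard facts.
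\begin{enumerate}
\item[(T1)] A knot $K$ bounds a disk of square $n$ in $Z^\circ$ if and only if $X_n(\overline K)$ embeds in $Z$. For closed $Z$, the knot is H-slice if and only if $X_0(\overline K)$ embeds inducing zero on $H_2$.
\item[(T2)] If $K$ bounds a disk of square $n_1$ in $Z_1^\circ$ and $\overline K$ bounds one of square $n_2$ in $Z_2^\circ$, then $Z_1\#Z_2$ contains a sphere of square $n_1+n_2$.
\item[(T3)] The framing of $K$ that extends over a disk of square $n$ is $-n$.
\end{enumerate}

\section{Special RBG links from string links}\label{sec:knots}
In this section we build knots $J$ and $J'$ with the same $0$-surgery. The knots in Theorem~\ref{thm:main} will be their mirrors.

\subsection{Patterns}
A \emph{pattern} is a knot $P\subset S^1\times D^2$. We write $P(C,t)$ for its $t$-twisted satellite with companion $C$, and $\overline P$ for the mirror pattern. Thus the mirror of $P(C,t)$ is $\overline P(\overline C,-t)$. A pattern is recorded by the two-component link formed by $P(U,0)$ and the \emph{axis} $\{pt\}\times\del D^2$.

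\begin{definition}
A pattern $P$ is \emph{balanced} if it has winding number zero and $P(U,0)$ is unknotted. Its \emph{transpose} $P^T$ is the balanced pattern obtained by viewing the axis as a knot in the exterior of $P(U,0)$, with the meridian of $P(U,0)$ as the preferred longitude.
\end{definition}

We do not distinguish patterns that differ by the rotation of $S^1\times D^2$ that reverses the core. With this understood, $(P^T)^T=P$.

Let $\Wh$ be the positive Whitehead pattern, and let $\Wh^4$ be its fourth untwisted iterate. For $q\geq1$ we define two patterns.
\begin{itemize}
\item $D_q$ is the $(q,1)$-cable of the curve $\Wh^4$, with respect to the Seifert framing.
\item Let $C_{4,-1}$ be the $(4,-1)$-cable of the core of $S^1\times D^2$, framed by the Seifert framing of the unknot $C_{4,-1}(U,0)$. Then $E_q$ is the satellite of this framed curve with pattern $\overline{D_q}$.
\end{itemize}
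Both are balanced, because untwisted doubles and $(p,\pm1)$-cables of the unknot are unknotted.

\begin{lemma}\label{lem:patterns}
Let $q\geq 1$.
\begin{enumerate}
\item[(a)] Let $C\subset S^3$ be a Legendrian knot with $\tb(C)=t$. In a standard neighborhood of $C$, the satellite $D_q(C,t)$ has a Legendrian representative with $\tb=q-1$ and $\rot=\pm q$. The sign depends on the orientation.
\item[(b)] The pattern $D_q^T$ bounds an immersed disk with one double point in $(S^1\times D^2)\times[0,1]$.
\item[(c)] Each of $D_q^T$ and $E_q$ bounds a locally flat disk in $(S^1\times D^2)\times[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Recall from \cite{Ng} that if $P\subset J^1(S^1)$ is a Legendrian pattern of winding number $w$, then its Legendrian satellite on $C$ is twisted $\tb(C)$ times and has
\[
\tb=w^2\tb(C)+\tb(P),\qquad \rot=w\rot(C)+\rot(P).
\]
The usual front for $\Wh$ has two positive crossings and two cusps, so $\tb=1$ and $\rot=0$. Apply this pattern to $C$ and stabilize once. The result has $\tb=0$ and $\rot=\pm1$, so its contact framing is its Seifert framing. After three more repetitions we get a representative of $\Wh^4(C,t)$ with $\tb=0$ and $\rot=\pm1$. Now apply the closure of the positive braid $\sigma_1\cdots\sigma_{q-1}$, which has $w=q$, $\tb=q-1$ and $\rot=0$.

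(b) There is an isotopy of the Whitehead link exchanging its components. It follows by induction that if the components of a Hopf link are doubled $i$ and $j$ times respectively, then the resulting link depends only on $i+j$. In particular, outside a thin neighborhood of $\Wh^4(U,0)$, the axis is isotopic to the fourth iterated double of a meridian of $\Wh^4(U,0)$. The cabling takes place inside that neighborhood. Hence $D_q^T$ is the fourth iterated double of some curve in the solid torus. One crossing change, at the last clasp, turns it into a trivial circle.

(c) The fourth iterated double of a curve $\gamma$ bounds a Casson tower of height four in $\nu(\gamma)\times[0,1]$, with one double point at each stage. Such a tower contains a locally flat disk with the same framed boundary \cite[Theorem A]{CP}. This proves the claim for $D_q^T$. For $E_q$, apply the same fact to the fourth negative double of $C_{4,-1}$, and join $q$ parallel copies of the disk by $q-1$ bands.
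\end{proof}

\subsection{The construction}\label{sec:construction}
From now on, $R$ is the right-handed trefoil. Write $S^3_1(R)$ as the union of the exterior of $R$ and a solid torus $D^2\times S^1$. Here the circles $\del D^2\times\{pt\}$ are $1$-framed longitudes of $R$, and the circles $\{pt\}\times S^1$ on the boundary are meridians of $R$.

Fix a nonzero point $x$ in the interior of $D^2$, and put $x'=-x$. Surgery on $\{x\}\times S^1$ with the product framing gives back $S^3$. In this $S^3$, the set $(D^2\setminus\nu(x))\times S^1$ is a tubular neighborhood of $R$ with a thinner one removed, and the $S^1$ factor is the angular coordinate of the normal disk. Choose disjoint closed arcs $I_1,I_2,I_3\subset S^1$ and set
\[
T_i=(D^2\setminus\nu(x))\times I_i\subset S^3.
\]
The $T_i$ are solid tori whose cores are $1$-framed parallels of $R$. The circles $\del D^2\times\{pt\}$ give the $1$-framing of each core, and we use them as the preferred longitudes. Thus a pattern $P$ placed in $T_i$ has knot type $P(R,1)$.

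Let $\ell\subset D^2$ be the radial segment from $x'$ to the boundary, and let $\delta_i=\ell\times I_i\subset T_i$. One side of this rectangle is $\{x'\}\times I_i$. The other three form an arc $\epsilon_i\subset\del T_i$. Let $\mu$ be the curve obtained from $\{x'\}\times S^1$ by replacing each $\{x'\}\times I_i$ with $\epsilon_i$, pushed slightly out of $T_i$. It is disjoint from the $T_i$. It is also isotopic to a meridian of $R$, so it is unknotted.

Now choose, for each $i$, a string link $s_i\cup s_i'\subset D^2\times I_i$, where $s_i$ has its ends at $x$ and $s_i'$ has its ends at $x'$. We require that the closure consist of two unknots with linking number zero. Let $P_i$ be the balanced pattern given by the closure of $s_i'$, with the closure of $s_i$ as the axis. Every balanced pattern arises in this way, since every link is the closure of a string link.

Inserting the three string links into $\{x,x'\}\times S^1$ gives a link $\kappa\cup\kappa'\subset S^3_1(R)$. Each $s_i$ is an unknotted arc, so an ambient isotopy supported in the balls $D^2\times I_i$ carries $\kappa$ to $\{x\}\times S^1$. We frame $\kappa$ by pulling back the product framing, and we frame $\kappa'$ similarly. Then surgery on either $\kappa$ or $\kappa'$ alone gives $S^3$. Define $J$ to be the image of $\kappa'$ after surgery on $\kappa$, and $J'$ to be the image of $\kappa$ after surgery on $\kappa'$.

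A \emph{fusion} of a link with four components is a knot obtained from it by three oriented band moves.

\begin{proposition}\label{prop:friends}
We have $S^3_0(J)\cong S^3_0(J')$. Moreover, $J$ is a fusion of $\mu\cup P_1\cup P_2\cup P_3$, and $J'$ is a fusion of $\mu\cup P_1^T\cup P_2^T\cup P_3^T$, where the $i$th pattern is placed in $T_i$.
\end{proposition}

\begin{proof}
Let $M$ be the result of surgery on both $\kappa$ and $\kappa'$. It is an integral surgery on $J$, and also on $J'$. Since the string links have linking number zero, $H_1(M)$ is presented by the same matrix as in the case of two parallel $0$-framed meridians of $R$:
\[
\begin{pmatrix}1&1&1\\1&0&0\\1&0&0\end{pmatrix}.
\]
This matrix is singular, so both surgery coefficients are zero.

To see $J$, straighten $\kappa$ and do the surgery. Then $J$ agrees with $\{x'\}\times S^1$ outside the $T_i$, and it meets $T_i$ in the arc $s_i'$. The exterior of the closure of $s_i$ is $T_i$ with a collar attached along an annulus in its boundary. Under this identification, the closure of $s_i'$ is isotopic to $s_i'\cup\epsilon_i$, and $\del D^2\times\{pt\}$ is a meridian of the axis. Thus $s_i'\cup\epsilon_i$, pushed into $T_i$, is the pattern $P_i$. Joining it to $\mu$ across a thin neighborhood of $\epsilon_i$, for each $i$, recovers $J$.

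Rotation of $D^2$ by $\pi$ exchanges $x$ and $x'$. It is isotopic to the identity on $\del D^2\times S^1$, so it extends over $S^3_1(R)$. The statement for $J'$ therefore follows from the statement for $J$.
\end{proof}

\begin{remark}
In the language of \cite[Section 4]{MP}, the curves $R$, $\kappa$ and $\kappa'$ form a special RBG link with $r=1$ and $l=0$. We will not need this description.
\end{remark}

\subsection{The choice of string links}
We will use Legendrian band sums; see for example \cite{DR}. Suppose that $L_0$ and $L_1$ are disjoint oriented Legendrian knots with linking number zero, joined by an arc. Then some oriented band sum along that arc has a Legendrian representative with
\begin{equation}\label{eq:band}
\tb=\tb(L_0)+\tb(L_1)+1,\qquad \rot=\rot(L_0)+\rot(L_1).
\end{equation}
Indeed, make the arc Legendrian and contract it, so that in the front it joins two facing cusps with compatible orientations. Then replace these cusps by two parallel strands. The twisting of the band is not prescribed, and it will not matter.

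\begin{proposition}\label{prop:choice}
For every $q\geq1$ there are $q'\geq1$ and string links with
\begin{equation}\label{eq:choice}
P_1=E_q^T,\qquad P_2=P_3=D_{q'},
\end{equation}
for which $J$ has a Legendrian representative with $\tb\geq|\rot|+1$. The knots $J$ and $J'$ are topologically slice.
\end{proposition}

\begin{proof}
Fix any first string link with $P_1=E_q^T$. Let $J_0$ be the knot $J$ obtained when the other two string links are trivial. For $i=2,3$, choose a thinner solid torus $T_i^0\subset T_i$, concentric with $T_i$ and disjoint from $\delta_i$. These are disjoint from $J_0$.

The trefoil $R$ has a Legendrian representative with $\tb=1$, and its Legendrian pushoffs are $1$-framed parallels. After an isotopy, we may therefore assume that $T_2^0$ and $T_3^0$ are standard neighborhoods of Legendrian trefoils with $\tb=1$. Make $J_0$ Legendrian by a further isotopy supported away from these two solid tori. We carry the $T_i$ and $\delta_i$ along. Let $t_0$ and $r_0$ be the resulting values of $\tb$ and $\rot$ for $J_0$. No choice so far involves $q'$.

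By Lemma~\ref{lem:patterns}(a), there are oriented Legendrian copies $L_2\subset T_2^0$ and $L_3\subset T_3^0$ of $D_{q'}$, both with $\tb=q'-1$, and with rotation numbers $q'$ and $-q'$. Join $L_i$ to the arc $J_0\cap T_i$ by an arc in the interior of $T_i$ that meets $\delta_i$ only at its endpoint. Let $J$ be the result of the two Legendrian band sums. Since $L_i$ is nullhomologous in $T_i^0$, all linking numbers vanish, and \eqref{eq:band} gives
\[
\tb(J)=t_0+2q',\qquad\rot(J)=r_0.
\]
For large $q'$ this satisfies the required inequality.

We must check that $J$ comes from string links as in \eqref{eq:choice}. For $i=2,3$, take $s_i=\{x\}\times I_i$ and $s_i'=J\cap T_i$. The curve $s_i'\cup\epsilon_i$ is a band sum of $L_i$ with $\del\delta_i$. The disk $\delta_i$ misses $L_i$ and the interior of the band, so this curve is isotopic to $L_i$ in $T_i$. Hence the closure of $s_i\cup s_i'$ is the link of the balanced pattern $D_{q'}$.

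Finally, $J'$ is a fusion of $\mu\cup E_q\cup D_{q'}^T\cup D_{q'}^T$. By Lemma~\ref{lem:patterns}(c), the last three components bound disjoint locally flat disks in the sets $T_i\times[0,1]$, inside a collar of $\del B^4$. The unknot $\mu$ can be capped off deeper in the ball. Thus $J'$ is topologically slice. Gluing the trace of $J$ to the exterior of this disk shows that $J$ is topologically slice in a homotopy ball, and hence in $B^4$ by \cite{Freedman}.
\end{proof}

\section{Nullhomologous embeddings of Stein traces}\label{sec:null}

\subsection{Closing up Lefschetz fibrations}\label{sec:lefschetz}
We first recall a standard way to embed a Stein domain in a closed manifold \cite{AO2, Eliashberg}, and explain how to control $b_2^+$.

If a knot $L$ has a Legendrian representative with $\tb\geq n+1$, then $X=X_n(L)$ is Stein. When $\tb=n+1$, the first Chern class evaluates to $\rot$ on a generator of $H_2(X)$; see \cite[Chapter 11]{GS}. By \cite{LoP, AO1}, the manifold $X$ has a positive Lefschetz fibration over $D^2$ with bounded fiber $F$. It can be chosen so that the open book on $\del X$ supports the contact structure induced by the Stein structure \cite[Appendix]{Plam}. Positive stabilization preserves these properties. We may thus assume that $\del F$ is connected, and that the genus of $F$ satisfies
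\begin{equation}\label{eq:genus}
g\geq6,\qquad g\equiv2\pmod4.
\end{equation}
Capping each fiber with a disk amounts to attaching a $2$-handle along the binding. It gives a simply connected Lefschetz fibration $\widehat X\to D^2$ with closed fiber $\Sigma$ of genus $g$.

Suppose we extend $\widehat X$ to a Lefschetz fibration $W\to S^2$. Then $W$ is obtained from $\widehat X$ by adding handles of index at least two, so it is simply connected. It is symplectic by \cite[Theorem 10.2.18]{GS}. To adjust its Betti numbers we use the following fibration.

\begin{theorem}[Korkmaz \cite{Korkmaz}]\label{thm:korkmaz}
For even $g$, the manifold $V_g=(\Sigma_{g/2}\times S^2)\,\#^4\bCP$ has a genus $g$ Lefschetz fibration over $S^2$ with $2g+4$ vanishing cycles, of which $2g+2$ are nonseparating.
\end{theorem}

Here $\Sigma_{g/2}$ is the closed surface of genus $g/2$. We have $\chi(V_g)=8-2g$ and $\sigma(V_g)=-4$. A fiber sum with $V_g$ therefore changes $(\chi+\sigma)/4$ by
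\[
\frac{(8-2g)-4+(4g-4)}{4}=\frac g2,
\]
which is odd by \eqref{eq:genus}. Since $b_2^+(W)=(\chi+\sigma)/2-1$, at most one such fiber sum is needed to arrange that $b_2^+(W)\equiv3\pmod4$.

Every mapping class of a closed surface is a product of right-handed Dehn twists, so an extension over $S^2$ always exists. We obtain:

\begin{lemma}\label{lem:embed}
If $L$ has a Legendrian representative with $\tb\geq n+1$, then $X_n(L)$ embeds in a closed manifold with property $\eta$.\qed
\end{lemma}

To make the embedding nullhomologous, we will have to restrict the Dehn twists used in the extension.

\subsection{Mapping classes that fix a homology class}
Let $g$ be as in \eqref{eq:genus}, let $a\in H_1(\Sigma)$ be primitive, and let $G_a\subset\Mod(\Sigma)$ be its stabilizer. We call a simple closed curve $c$ \emph{orthogonal to $a$} if $a\cdot[c]=0$. In that case the right-handed twist $t_c$ lies in $G_a$.

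Represent $a$ by an oriented simple closed curve $\gamma$. View $\Sigma$ as a cyclic chain of $g-1$ tori, each with two boundary circles, with $\gamma$ as one of these circles. Let $\rho$ be the rotation of the chain by one step. It has order $g-1$. The curves $\rho^j(\gamma)$ all represent $a$, so $\rho\in G_a$.

\begin{lemma}\label{lem:mcg}
\begin{enumerate}
\item[(a)] The fiber of $V_g$ can be identified with $\Sigma$ so that all vanishing cycles are orthogonal to $a$.
\item[(b)] For every $\phi\in G_a$ there is a product $\omega$ of right-handed twists along curves orthogonal to $a$ such that $\omega\phi$ is a power of $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a pair $(c,b)$, consisting of a simple closed curve and a homology class, \emph{generic} if $b\cdot[c]=0$ and $\{[c],b\}$ extends to a basis of $H_1(\Sigma)$. The mapping class group acts transitively on generic pairs. Indeed, $\{[c],b\}$ extends to a symplectic basis, $\Mod(\Sigma)$ surjects onto $\operatorname{Sp}(2g,\Z)$, and the Torelli group acts transitively on the simple closed curves in a given primitive class; see \cite[Chapter 6]{FM}.

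(a) Let $\Lambda$ be the kernel of the surjection $H_1(\Sigma)\to H_1(V_g)=\Z^g$. It contains the classes of all vanishing cycles, and its orthogonal complement $\Lambda^\perp$ is a summand of rank $g$. Let $c_0$ be a nonseparating vanishing cycle. Choose a complementary summand to $\Lambda^\perp$. Then choose a basis $e_1,\dots,e_g$ of $\Lambda^\perp$ such that the component of $[c_0]$ in $\Lambda^\perp$ is a multiple of $e_1$. Since $[c_0]$ is primitive, the pair $(c_0,e_2)$ is generic.

By transitivity, for \emph{any} generic pair $(c,a)$ we can conjugate the monodromy of $V_g$ so that all vanishing cycles are orthogonal to $a$, and one of them is $c$. This proves (a). The product of the twists along the vanishing cycles is the identity. So we also learn that $t_c^{-1}$ is a product of right-handed twists along curves orthogonal to $a$.

(b) Let $\Gamma$ be the group generated by the twists $t_c$ with $(c,a)$ generic. It is a normal subgroup of $G_a$. We have just seen that each of its elements is a product of right-handed twists along curves orthogonal to $a$. It therefore suffices to show that $\Gamma$ and $\rho$ generate $G_a$. Let $H$ be the subgroup that they generate.

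The stabilizer of the oriented curve $\gamma$ is a quotient of the mapping class group of $\Sigma$ cut along $\gamma$. The cut surface has genus at least two, so this group is generated by twists along curves that do not separate the cut surface \cite[Chapter 4]{FM}. Each such curve forms a generic pair with $a$. Thus the stabilizer of $\gamma$ lies in $\Gamma$.

Consider the graph whose vertices are the isotopy classes of oriented simple closed curves representing $a$, with edges between disjoint curves. It is connected for $g\geq3$, by a theorem of Putman \cite{Putman}; see also \cite{HM}. A neighbor $\gamma'$ of $\gamma$ cuts $\Sigma$, together with $\gamma$, into two pieces whose genera add up to $g-1$. By the classification of surfaces, an element of the stabilizer of $\gamma$ takes some $\rho^j(\gamma)$ to $\gamma'$. So all neighbors of $\gamma$ lie in the orbit $H\gamma$, and by connectivity this orbit contains every vertex. Since $H$ contains the stabilizer of $\gamma$, we conclude that $H=G_a$.
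\end{proof}

\subsection{Killing the homology of the trace}

\begin{proof}[Proof of Theorem~\ref{thm:null}]
Since $\tb+\rot$ is odd, we can stabilize $J$ until $\tb=1$ and $\rot=0$. Then $X=X_0(J)$ is Stein with $c_1=0$. Form $\widehat X\to D^2$ as in Section~\ref{sec:lefschetz}, and let $\phi\in\Mod(\Sigma)$ be its monodromy. By (T1), it is enough to extend $\widehat X$ over $S^2$ so that $H_2(X)$ dies and $b_2^+\equiv 3\pmod 4$.

The group $H_2(X)=\Z$ is generated by the class of a closed surface $S\subset\del X$. The binding is a nullhomologous knot, so after adding tubes we may assume that $S$ misses a neighborhood of it. Then $S$ also lies in the mapping torus $\del\widehat X$. Let $\theta\in H^1(\del\widehat X)$ be its Poincar\'e dual, and define $a\in H_1(\Sigma)$ by
\[
\theta([c])=a\cdot[c]\quad\text{for all curves }c\subset\Sigma.
\]
The map $H_1(F)\to H_1(\del X)=\Z$ is onto, so some curve in $F$ has intersection number one with $S$. Hence $a$ is primitive. It is fixed by $\phi$, since $\theta$ is defined on the whole mapping torus.

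For any Lefschetz fibration, let $e$ denote the Euler class of the tangent bundle along the fibers. This bundle is defined away from finitely many points, so $e$ is a cohomology class on the total space. Away from the binding, the contact structure $\xi$ on $\del X$ is homotopic to the field of planes tangent to the pages, because a Reeb field is transverse to both. Therefore
\begin{equation}\label{eq:euler}
\langle e,[S]\rangle=\langle c_1(\xi),[S]\rangle=0.
\end{equation}

Use Lemma~\ref{lem:mcg}(b) to write $\omega\phi=\rho^j$ with $0\leq j\leq g-2$. Add one critical point for each twist in $\omega$. We get a Lefschetz fibration $X_1\supset\widehat X$ over a larger disk, and $\del X_1$ is the mapping torus of $\rho^j$. The cobordism from $\del\widehat X$ to $\del X_1$ consists of $2$-handles attached along curves on which $\theta$ vanishes. So $\theta$ extends over it. Let $\alpha\in H_2(\del X_1)$ be Poincar\'e dual to the restriction of this extension. Then $\alpha=[S]$ in $H_2(X_1)$, and $\alpha$ intersects a fiber in the class $\pm a$.

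We can write down another cycle in $\del X_1$ that intersects a fiber in $\pm a$. Take the annulus $\gamma\times[0,1]$ in the mapping torus. If $j>0$, close it up with the genus $j$ subsurface between $\gamma$ and $\rho^j(\gamma)$. Call the resulting class $\alpha_j$. The tangent vector to $\gamma$ trivializes the fiberwise tangent bundle over the annulus, and the subsurface has Euler characteristic $-2j$. Hence $\langle e,\alpha_j\rangle=\pm2j$.

By the Wang sequence, $\alpha=\pm\alpha_j+k[\Sigma]$ for some integer $k$. Now \eqref{eq:euler} gives
\[
0=\langle e,\alpha\rangle=\pm2j+k(2-2g).
\]
Since $0\leq j\leq g-2$, this forces $j=k=0$. In other words, $\del X_1=\Sigma\times S^1$ and $\alpha=\pm[\gamma\times S^1]$. In the closed fibration $W=X_1\cup(\Sigma\times D^2)$, the torus $\gamma\times S^1$ bounds $\gamma\times D^2$. Thus $[S]=0$ in $H_2(W)$.

As noted in Section~\ref{sec:lefschetz}, $W$ is simply connected and symplectic. If $b_2^+(W)\equiv1\pmod4$, append to $\omega$ the monodromy word of $V_g$, chosen as in Lemma~\ref{lem:mcg}(a). The argument above applies equally well to the longer word, and the new manifold has $b_2^+\equiv3\pmod4$.
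\end{proof}

\section{An obstruction from the Bauer--Furuta invariant}\label{sec:BF}

\subsection{Manifolds without spheres of square one}
Let $Z$ be a $4$-manifold with $b_1=0$ whose boundary is empty or a rational homology sphere, and let $\s$ be a spin$^c$ structure on it. The Bauer--Furuta invariant \cite{BF}, and its relative version due to Manolescu \cite{Man1}, are $S^1$-equivariant stable maps. After forgetting the circle action, they give a stable homotopy class
\[
\psi(Z,\s)\in\pi_*\bigl(\SWF(\del Z,\s)\bigr).
\]
Here $\SWF$ is the Seiberg--Witten Floer spectrum, which is taken to be the sphere spectrum when $Z$ is closed. We use the following properties.
\begin{enumerate}
\item[(B1)] If $Z_1$ is closed, then $\psi(Z_1\#Z_2,\s_1\#\s_2)=\psi(Z_1,\s_1)\cdot\psi(Z_2,\s_2)$. For closed $Z_2$ this is Bauer's theorem \cite{Bauer}. In general it is the gluing theorem along $S^3$; see \cite{Man2, KLS}.
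\item[(B2)] If $Z$ has property $\eta$, then $\psi(Z,\s)$ is the Hopf map $\eta$ for some $\s$ \cite[Proposition 4.4]{Bauer}.
\item[(B3)] We have $\psi(\bCP,\s)=\pm1$ when $c_1(\s)$ is a generator \cite{BF, Bauer}. We have $\psi(\CP,\s)=0$ for every $\s$, because $\CP$ has $b_2^+>0$ and a metric of positive scalar curvature.
\end{enumerate}

Consider the knot and the negative definite manifold
\[
A=C_{4,-1}(R,1),\qquad N=X_{-14}(\overline A)=-X_{14}(A).
\]
The knot $A$ is the $(4,3)$-cable of the right-handed trefoil, so its Seifert genus is $4\cdot1+(4-1)(3-1)/2=7$. Let $\s_0$ be the spin$^c$ structure on $N$ with $c_1(\s_0)=0$.

\begin{lemma}\label{lem:N}
The map $\psi(N,\s_0)$ is a stable homotopy equivalence from a sphere to $\SWF(\del N,\s_0)$.
\end{lemma}

\begin{proof}
In the usual labeling of spin$^c$ structures on $S^3_{14}(A)$ by $\Z/14$, the restriction of $\s_0$ has label $7$. Every integer $s\equiv7\pmod{14}$ satisfies $|s|\geq g(A)$. The integer surgery formula \cite{OS} then shows that $HF^+(S^3_{14}(A),7)$ is the same graded $\Z[U]$-module as for the unknot. Thus it is a single tower $\Z[U,U^{-1}]/U\Z[U]$, with lowest degree
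\[
\frac{(14-2\cdot7)^2-14}{4\cdot14}=-\frac14.
\]
Reversing orientation, we see that $HF^+(\del N,\s_0)$ is a single tower with lowest degree $1/4$.

For rational homology spheres, $HF^+$ is isomorphic to the reduced Borel homology $\widetilde H_*^{S^1}(\SWF)$ as an absolutely graded $\Z[U]$-module. This is the theorem of Lidman and Manolescu \cite{LM}, combined with \cite{KLT} and the comparison of gradings in \cite{CG, HuR, Ramos}.

Since $b_2^+(N)=0$, the equivariant invariant of $(N,\s_0)$ is a map
\[
\bigl(\mathbb C^{d}\bigr)^+\longrightarrow\SWF(\del N,\s_0),\qquad d=\frac{c_1(\s_0)^2-\sigma(N)}8=\frac18,
\]
which is an equivalence on the $S^1$-fixed points \cite{Man1}. (As usual, the rational suspension is formal.) By localization, it induces an isomorphism on Borel homology in large degrees. On both sides the Borel homology is a single tower with lowest degree $1/4$, and the induced map commutes with $U$. So it is an isomorphism in every degree. By the Gysin sequence, the map is also an isomorphism on ordinary integral homology. The claim follows from Whitehead's theorem.
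\end{proof}

\begin{proposition}\label{prop:nosphere}
If $Z$ and $Y$ have property $\eta$ and $k\geq0$, then $Z\#Y\#N\,\#^k\bCP$ contains no embedded sphere of square $1$.
\end{proposition}

\begin{proof}
By (B1), (B2), (B3) and Lemma~\ref{lem:N}, there is a spin$^c$ structure on this manifold whose invariant is $\pm\eta^2$ composed with an equivalence. This is nonzero. On the other hand, a sphere of square $1$ would split off a $\CP$ summand. Then (B1) and (B3) would make the invariant vanish for every spin$^c$ structure.
\end{proof}

\subsection{Disks of large square}
We now construct the disks that will serve as caps. The essential point is that the constant $c_0$ below is independent of both $q$ and $q'$.

\begin{proposition}\label{prop:cap}
There is an integer $c_0$ with the following property. Let $q,q'\geq1$, and let $J'$ be constructed from any string links satisfying \eqref{eq:choice}. Then for every $n\leq q-c_0$ there are a manifold $Y$ with property $\eta$ and an integer $k\geq0$ such that $J'$ bounds a disk of square $n$ in $(Y\#N\,\#^k\bCP)^\circ$.
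\end{proposition}

We begin with a lemma about a fixed link. Regard $A$ as the pattern $C_{4,-1}$ placed in $T_1$, so that $\mu\cup A$ is a two-component link in $S^3$. This link is well defined, since the unoriented pattern $C_{4,-1}$ is preserved by the rotation that reverses the core.

\begin{lemma}\label{lem:norman}
For some $k_0$, the knots $A$ and $\mu$ bound disjoint disks $\Delta_A$ and $\Delta_\mu$ in $(N\,\#^{k_0}\bCP)^\circ$, where $\Delta_A$ has square $-15$.
\end{lemma}

\begin{proof}
By (T1), the knot $A$ bounds a disk of square $-14$ in $N^\circ$. Blow up a point on this disk, and let $\Delta_A$ be the proper transform. It has square $-15$ and meets the exceptional sphere transversely in one point.

Choose an immersed disk for $\mu$ transverse to $\Delta_A$. We remove its intersections with $\Delta_A$ by Norman's trick \cite{Norman}. For each intersection point, take a separate generic pushoff of the exceptional sphere, and tube the disk to this pushoff along an arc in $\Delta_A$. The pushoffs may meet each other and the disk, but the result is an immersed disk for $\mu$ that is disjoint from $\Delta_A$. Blowing up its double points gives $\Delta_\mu$ and does not affect $\Delta_A$.
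\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cap}]
Fix disks as in Lemma~\ref{lem:norman}. Let $e_0$ be the square of $\Delta_\mu$, and put $c_0=10-e_0$. We build the disk for $J'$ from the boundary inward.

By Proposition~\ref{prop:friends}, three band moves give a connected planar cobordism in $S^3\times[0,1]$ from $J'$ to a link $\mu\cup a_1\cup a_2\cup a_3$. Here $a_1$ is $E_q$ placed in $T_1$, and $a_2$ and $a_3$ are copies of $D_{q'}^T$ placed in $T_2$ and $T_3$. Each $a_i$ is nullhomologous in $T_i$, so all linking numbers vanish. Hence the cobordism has normal Euler number zero relative to the Seifert framings. It remains to cap off the four components by disjoint disks, and the square of the resulting disk will be the sum of their squares.

By Lemma~\ref{lem:patterns}(b), the components $a_2$ and $a_3$ bound immersed disks in $T_2\times[1,2]$ and $T_3\times[1,2]$, each with one double point. Blowing up these two points gives embedded disks, each of square $0$ or $-4$. Let $e_1\geq-8$ be the sum of the two squares. The other components $\mu$ and $a_1$ run straight across $S^3\times[1,2]$.

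Now attach $(N\,\#^{k_0}\bCP)^\circ$ along $S^3\times\{2\}$, and cap off $\mu$ with $\Delta_\mu$. The last component $a_1$ is a satellite of $A$. The pattern $C_{4,-1}$ has winding number $4$ and $T_1$ is $1$-framed, so the framing used to define $E_q$ becomes the $16$-framing of $A$. Thus
\[
a_1=\overline{D_q}(A,16).
\]
Let $B\cong D^2\times D^2$ be a tubular neighborhood of $\Delta_A$ disjoint from $\Delta_\mu$. After an isotopy in $T_1$, we may assume that $a_1$ lies in the solid torus $\nu(A)=B\cap S^3$. In the $3$-sphere $\del B$ this solid torus is unknotted. Its $0$-framing there is the framing that extends over $\Delta_A$, which is the $15$-framing of $A$ by (T3). Therefore, as a knot in $\del B$, the curve $a_1$ is
\[
L=\overline{D_q}(U,1).
\]
Since $a_1$ is nullhomologous in $\nu(A)$, its Seifert framings in $\del B$ and in $S^3$ agree.

The mirror of $L$ is $D_q(U,-1)$. Apply Lemma~\ref{lem:patterns}(a) to the Legendrian unknot with $\tb=-1$. We find that $\overline L$ has a Legendrian representative with $\tb=q-1$. Set
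\[
m=n-e_0-e_1\leq(q-10+e_0)-e_0+8=q-2.
\]
By Lemma~\ref{lem:embed}, the trace $X_m(\overline L)$ embeds in a manifold $Y$ with property $\eta$. By (T1), the knot $L$ bounds a disk of square $m$ in $Y^\circ\cong B\#Y$. We take the connected sum with $Y$ inside $B$, and use this disk to cap off $a_1$.

We have built a disk for $J'$ in $(Y\#N\,\#^{k_0+2}\bCP)^\circ$. Its square is $m+e_0+e_1=n$.
\end{proof}

\section{Exotic pairs}\label{sec:proof}

\begin{proof}[Proofs of Theorems~\ref{thm:main} and~\ref{thm:strong}]
Given $c\geq0$, choose $q\geq1$ with $q-c_0\geq c+1$, where $c_0$ is the constant from Proposition~\ref{prop:cap}. Then choose $q'$ and the string links as in Proposition~\ref{prop:choice}. Let
\[
K=\overline J,\qquad K'=\overline{J'}.
\]
By Propositions~\ref{prop:friends} and~\ref{prop:choice}, these knots have homeomorphic $0$-surgeries and are topologically slice. By Theorem~\ref{thm:null}, the knot $K$ is H-slice in a closed, simply connected, symplectic manifold $W$ with $b_2^+\equiv3\pmod4$. In particular, $W$ has property $\eta$. Blowing up if necessary, we may also assume that $\sigma(W)\neq0$.

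Suppose that $Z$ has property $\eta$, and that $K'$ bounds a disk of square $n_0\geq-c$ in $Z^\circ$. Then $1-n_0\leq q-c_0$. By Proposition~\ref{prop:cap}, the mirror knot $J'$ bounds a disk of square $1-n_0$ in some $(Y\#N\,\#^k\bCP)^\circ$, where $Y$ has property $\eta$. By (T2), there is a sphere of square $1$ in $Z\#Y\#N\,\#^k\bCP$. This contradicts Proposition~\ref{prop:nosphere}, and proves the assertion about $K'$ in Theorem~\ref{thm:strong}. A nullhomologous disk has square zero, so taking $Z=W$ shows that $K'$ is not H-slice in $W$.

Finally, remove the nullhomologous copy of $X_0(J)$ from $W$, and glue in $X_0(J')$ by the $0$-surgery homeomorphism. By \cite[Lemma 3.3]{MP}, the resulting manifold $W'$ is simply connected, it has the intersection form of $W$, and $K'$ is H-slice in it. By Freedman's theorem \cite{Freedman}, it is homeomorphic to $W$. A diffeomorphism $W'\to W$ would preserve orientation, because $\sigma(W)\neq0$. It would therefore make $K'$ H-slice in $W$, which we have excluded.
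\end{proof}

\begin{remark}
Since $K'$ is H-slice in $W'$, Theorem~\ref{thm:strong} shows that $W'$ does not have property $\eta$. In particular, $W'$ admits no symplectic structure compatible with its orientation. This is deduced from the knot, without computing any invariant of $W'$ directly.
\end{remark}

\begin{remark}
Every knot bounds a disk of some square in a blow-up of the $K3$ surface, and such blow-ups have property $\eta$. Hence, as $c$ grows, Theorem~\ref{thm:strong} yields infinitely many different pairs $(K,K')$.
\end{remark}

Our obstruction uses the congruence $b_2^+\equiv3\pmod4$ and a nonzero Seiberg--Witten invariant. It says nothing about the following case, which includes the definite manifolds considered in \cite{MP}.

\begin{question}
Can \eqref{eq:goal} hold with $W=\#^m\CP\,\#^n\bCP$, for some $m,n\geq0$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AO1} S. Akbulut and B. Ozbagci, \emph{Lefschetz fibrations on compact Stein surfaces}, Geom. Topol. \textbf{5} (2001).

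\bibitem{AO2} S. Akbulut and B. Ozbagci, \emph{On the topology of compact Stein surfaces}, Int. Math. Res. Not. (2002).

\bibitem{AP} A. Akhmedov and B. D. Park, \emph{Homotopy four-spheres, projective planes, and circle surgery}, arXiv:2612.08655.

\bibitem{Bauer} S. Bauer, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants: II}, Invent. Math. \textbf{155} (2004).

\bibitem{BF} S. Bauer and M. Furuta, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants: I}, Invent. Math. \textbf{155} (2004).

\bibitem{CP} J. C. Cha and M. Powell, \emph{Casson towers and slice links}, Invent. Math. \textbf{205} (2016).

\bibitem{CG} D. Cristofaro-Gardiner, \emph{The absolute gradings on embedded contact homology and Seiberg--Witten Floer cohomology}, Algebr. Geom. Topol. \textbf{13} (2013).

\bibitem{DR} G. Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. \textbf{14} (2016).

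\bibitem{DG} N. M. Dunfield and S. Gong, \emph{Ribbon concordances and slice obstructions: experiments and examples}, arXiv:2512.21825.

\bibitem{Eliashberg} Y. Eliashberg, \emph{A few remarks about symplectic filling}, Geom. Topol. \textbf{8} (2004).

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{Freedman} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem{FGMW} M. Freedman, R. Gompf, S. Morrison and K. Walker, \emph{Man and machine thinking about the smooth $4$-dimensional Poincar\'e conjecture}, Quantum Topol. \textbf{1} (2010).

\bibitem{GS} R. E. Gompf and A. I. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, American Mathematical Society, 1999.

\bibitem{HM} A. Hatcher and D. Margalit, \emph{Generating the Torelli group}, Enseign. Math. \textbf{58} (2012).

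\bibitem{HR} M. Hedden and K. Raoux, \emph{Knot Floer homology and relative adjunction inequalities}, Selecta Math. \textbf{29} (2023).

\bibitem{HuR} Y. Huang and V. G. B. Ramos, \emph{An absolute grading on Heegaard Floer homology by homotopy classes of oriented $2$-plane fields}, J. Symplectic Geom. \textbf{15} (2017).

\bibitem{IMT} N. Iida, A. Mukherjee and M. Taniguchi, \emph{An adjunction inequality for the Bauer--Furuta type invariants, with applications to sliceness and $4$-manifold topology}, arXiv:2102.02076.

\bibitem{KLS} T. Khandhawit, J. Lin and H. Sasahira, \emph{Unfolded Seiberg--Witten Floer spectra, II: Relative invariants and the gluing theorem}, J. Differential Geom. \textbf{124} (2023).

\bibitem{Korkmaz} M. Korkmaz, \emph{Noncomplex smooth $4$-manifolds with Lefschetz fibrations}, Int. Math. Res. Not. (2001).

\bibitem{KLT} \c{C}. Kutluhan, Y.-J. Lee and C. H. Taubes, \emph{$HF=HM$, I--V}, Geom. Topol. \textbf{24} (2020).

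\bibitem{LM} T. Lidman and C. Manolescu, \emph{The equivalence of two Seiberg--Witten Floer homologies}, Ast\'erisque \textbf{399} (2018).

\bibitem{LoP} A. Loi and R. Piergallini, \emph{Compact Stein surfaces with boundary as branched covers of $B^4$}, Invent. Math. \textbf{143} (2001).

\bibitem{Man1} C. Manolescu, \emph{Seiberg--Witten--Floer stable homotopy type of three-manifolds with $b_1=0$}, Geom. Topol. \textbf{7} (2003).

\bibitem{Man2} C. Manolescu, \emph{A gluing theorem for the relative Bauer--Furuta invariants}, J. Differential Geom. \textbf{76} (2007).

\bibitem{MMP} C. Manolescu, M. Marengon and L. Piccirillo, \emph{Relative genus bounds in indefinite four-manifolds}, arXiv:2012.12270.

\bibitem{MP} C. Manolescu and L. Piccirillo, \emph{From zero surgeries to candidates for exotic definite four-manifolds}, J. Lond. Math. Soc. \textbf{108} (2023); arXiv:2102.04391.

\bibitem{Nak1} K. Nakamura, \emph{Trace embeddings from zero surgery homeomorphisms}, arXiv:2203.14270.

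\bibitem{Nak2} K. Nakamura, \emph{Torus surgery on knot traces}, arXiv:2503.20684.

\bibitem{Ng} L. Ng, \emph{The Legendrian satellite construction}, arXiv:math/0112105.

\bibitem{Norman} R. A. Norman, \emph{Dehn's lemma for certain $4$-manifolds}, Invent. Math. \textbf{7} (1969).

\bibitem{OAI} OpenAI, \emph{Exotic four-spheres detected by Khovanov homology}, preprint, December 2026.

\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and integer surgeries}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem{Plam} O. Plamenevskaya, \emph{Contact structures with distinct Heegaard Floer invariants}, Math. Res. Lett. \textbf{11} (2004).

\bibitem{Putman} A. Putman, \emph{A note on the connectivity of certain complexes associated to surfaces}, Enseign. Math. \textbf{54} (2008).

\bibitem{Ramos} V. G. B. Ramos, \emph{Absolute gradings on ECH and Heegaard Floer homology}, Quantum Topol. \textbf{9} (2018).

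\bibitem{Taubes} C. H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994).

\bibitem{Ver} A. Verjovsky, \emph{Conditional consequences of the proposed exotic four-spheres for four-manifolds and solenoids}, arXiv:2612.09805.

\bibitem{Yasui} K. Yasui, \emph{Corks, exotic $4$-manifolds and knot concordance}, arXiv:1505.02551.

\end{thebibliography}

\end{document}
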